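\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=85pt]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\newcommand{\dimHD}{\operatorname{dim_{HD}}}
\newcommand{\dimL}{\operatorname{dim_{L}}}
\newcommand{\dimB}{\operatorname{\overline{dim}_{B}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ua}{{\underline{a}}}
\newcommand{\uc}{{\underline{c}}}
\newcommand{\ue}{{\underline{e}}}
\newcommand{\uu}{{\underline{u}}}
\newcommand{\ba}{{\mathbf{a}}}
\newcommand{\bb}{{\mathbf{b}}}
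\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\begin{document}

\title[Density of stable intersections]{Cantor sets in higher dimensions:\\ density of stable intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any intersection of two regular Cantor sets in $\R^d$ whose Hausdorff dimensions add up to more than $d$ can be made $\cC^{1+\alpha}$ stable by a $\cC^\infty$ small perturbation. No conformality, bunching or domination is assumed. This extends to all dimensions the density of stable intersections proved by Moreira and Yoccoz on the real line. The perturbation consists of translations of small cylinders and a small rigid motion. It therefore produces stably intersecting pairs of exactly homothetical Cantor sets with any prescribed dimensions in $(0,d)$ of sum larger than $d$, and it applies to holomorphic Cantor sets. We also deduce that the Hausdorff dimension of a generic regular Cantor set in $\R^d$ equals its Lyapunov dimension.
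\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Persistent homoclinic tangencies arise from pairs of Cantor sets that cannot be pulled apart. Since Newhouse discovered this mechanism \cite{Newhouse}, intersections of dynamically defined Cantor sets have been a basic subject in bifurcation theory.

Two regular Cantor sets $K,K'\subset\R^d$ have $\cC^{1+\alpha}$ \emph{stable intersection} if they still meet after any small $\cC^{1+\alpha}$ perturbation of their generators and any small translation (see \S\ref{sec:pre}). If their upper box dimensions add up to less than $d$, then $K-K'$ has zero Lebesgue measure and the intersection cannot be stable. It is natural to ask whether this is the only obstruction.

\begin{question*}
If the dimensions of two intersecting regular Cantor sets in $\R^d$ add up to more than $d$, can the intersection be made stable by a small perturbation?
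\end{question*}

For $d=1$, Moreira and Yoccoz \cite{MY} gave a positive answer and so proved a conjecture of Palis \cite{Palis}. Takahashi \cite{Takahashi} obtained a related result for self-similar sets. Ara\'ujo, Moreira and Zamudio \cite{AMZ} extended the theorem of \cite{MY} to conformal Cantor sets in $\C$, with stability understood within the conformal class.

Outside these settings, the stable intersections known to us are specially constructed examples. Asaoka \cite{Asaoka} used blenders to build $\cC^1$ stable intersections for $d\ge2$; on the line there are none \cite{Moreira}. Nassiri and Zareh Bidaki \cite{NZ1} proved a covering criterion for Cantor sets that satisfy a bunching condition. From it they obtained, in every dimension, a nearly homothetical pair with $\cC^{1+\alpha}$ stable intersection in which one set has arbitrarily small dimension \cite[Theorems A and B]{NZ1}. Their sequel \cite{NZ2} constructs examples with prescribed box dimensions of sum larger than $d$. The case of Cantor sets that are not bunched is singled out in \cite{NZ1} as a major difficulty.

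We answer the question for all regular Cantor sets in all dimensions. The hypothesis involves the Lyapunov dimension $\dimL(K)$, recalled in \S\ref{sec:dim}, which satisfies $\dimHD(K)\le\dimB(K)\le\dimL(K)$. We write $K(g)$ for the Cantor set generated by $g$.

\begin{theoremain}[Density of stable intersections]\label{thm:main}
Let $d\ge1$ and $\alpha\in(0,1)$. Let $K=K(g)$ and $K'=K(g')$ be $\cC^{1+\alpha}$ regular Cantor sets in $\R^d$ such that $K\cap K'\neq\emptyset$ and
\[
\dimL(K)+\dimL(K')>d .
\]
Then there are smooth maps $\Omega,\Omega'$, arbitrarily small in the $\cC^\infty$ topology, and a rigid motion $\mathsf T$, arbitrarily close to the identity, such that
\[
K(g-\Omega)\quad\text{and}\quad \mathsf T\big(K(g'-\Omega')\big)
\]
have $\cC^{1+\alpha}$ stable intersection. Moreover, $\Omega$ and $\Omega'$ are locally constant near $K(g-\Omega)$ and $K(g'-\Omega')$, respectively.
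\end{theoremain}

The theorem applies in particular when $\dimHD(K)+\dimHD(K')>d$. The number $d$ cannot be lowered. Since the perturbation is locally constant, affine Cantor sets remain affine, for a finer Markov partition. This gives the following sharp form of \cite[Theorems A and B]{NZ1}.

\begin{theoremain}\label{thm:examples}
Let $\alpha\in(0,1)$ and $s,s'\in(0,d)$ with $s+s'>d$. There are affine homothetical Cantor sets $K,K'\subset\R^d$ with $\dimHD(K)=s$ and $\dimHD(K')=s'$ which have $\cC^{1+\alpha}$ stable intersection.
\end{theoremain}

Here \emph{homothetical} means that the derivative of the generator is a multiple of the identity. In even dimension these sets are thus holomorphic, and their intersection survives non-holomorphic perturbations too. For $d\ge2$ they lie outside the reach of the covering condition of \cite{NZ1}, because their renormalization operators do not move the unimodular part of a relative position.

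The density statement also has a complex version.

\begin{theoremain}\label{thm:complex}
Suppose in Theorem \ref{thm:main} that $\R^d=\C^{d/2}$ and that $g,g'$ are holomorphic. Then the linear part of $\mathsf T$ can be taken unitary. Hence the two stably intersecting Cantor sets have generators that are holomorphic near them.
\end{theoremain}

\subsection{Generic pairs}
Let $\cG^r,\cG'^r$ be the spaces of $\cC^r$ generators with two given systems of pieces. Fix $\alpha\in(0,1)$, and let $I_s(K,K')$ be the set of $t\in\R^d$ for which $K$ and $K'+t$ have $\cC^{1+\alpha}$ stable intersection. It is an open subset of $\R^d$ contained in $K-K'$.

\begin{theoremain}\label{thm:palis}
Let $r\in\{2,3,\dots,\infty\}$.
\begin{enumerate}
\item There is an open and dense subset of $\cG^r\times\cG'^r$ in which every pair with $\dimHD(K)+\dimHD(K')>d$ has $I_s(K,K')\ne\emptyset$. In particular $K-K'$ contains a ball.
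\item For a residual set of pairs, $K-K'$ has zero Lebesgue measure if $\dimHD(K)+\dimHD(K')<d$, and $I_s(K,K')$ is dense in $K-K'$ if $\dimHD(K)+\dimHD(K')>d$.
\end{enumerate}
\end{theoremain}

The proof uses the following by-product of Theorem \ref{thm:main}. For $d=2$ it is contained in a recent theorem of Li, Pan, Tong and Xu \cite{LPTX}, which covers all surface repellers and is proved by different methods.

\begin{theoremain}\label{thm:dim}
Let $d\ge1$ and $r\in(1,\infty]$. For $g$ in a residual subset of $\cG^r$, the Hausdorff, box and Lyapunov dimensions of $K(g)$ coincide.
\end{theoremain}

Two points remain open. We do not treat the critical level $\dimL(K)+\dimL(K')=d$, and we do not know that it is nowhere dense among non-conformal pairs. Also, in \cite{MY,AMZ} the density of $I_s$ in $K-K'$ holds on an open and dense set of pairs, whereas we obtain it on a residual set.

\subsection{About the proofs}
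From Moreira and Yoccoz \cite{MY} we take the overall plan: find a set of relative positions that is recurrent under renormalization, by translating cylinders at random. Random translations were also used to create blenders by Moreira and Silva \cite{MS} and by Avila, Crovisier and Wilkinson \cite{ACW}. Three further ingredients are needed here.

The first is the description of relative positions. When $K$ and $K'$ have different Lyapunov spectra, the relative position of two small cylinders leaves every compact subset of the affine group. We record instead the pull-back of the diagonal of $\R^d\times\R^d$, which we call a \emph{leaf}. Write the two dimensions, slightly decreased, as $k+\nu$ and $k'+\nu'$ with $k+k'=d-1$ and $\nu+\nu'>1$. We zoom in so that the $(k+1)$-th contraction rate of $K$ matches the $(k'+1)$-th rate of $K'$. Leaves then stay flat without any bunching. Only one real parameter, the ratio of two components of the conormal form, has to be kept under control. All this takes place in a horseshoe built in Lyapunov charts, following Katok \cite{Katok} (see also \cite{ACW,CPZ}).

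The second ingredient replaces Marstrand's theorem and the scale recurrence lemma of \cite{MY}. Two preliminary rounds of random translations ensure that \emph{no} leaf meets many more cylinders than expected. Combining large deviations with a net of parameters is a familiar device for random fractals \cite{SS}. Here it works because the relevant leaves fall into only polynomially many classes.

The third is a simple recurrent set: the leaves that carry nearly the average amount of mass. A third round of translations makes it recurrent.

\subsection*{Organization}
Section \ref{sec:pre} contains definitions and the perturbation lemma. Leaves are introduced in Section \ref{sec:leaves} and the horseshoes in Section \ref{sec:horse}. Section \ref{sec:words} gives the geometric estimates, and Section \ref{sec:rec} constructs the recurrent set. The theorems are proved in Section \ref{sec:proofs}. The appendix contains the graph transform.

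\section{Preliminaries}\label{sec:pre}

\subsection{Basic notations}
\begin{itemize}
\item $B(z,\varrho)$ is an open Euclidean ball, and $B^E_R$ is the ball of radius $R$ about the origin of a space $E$.
\item $m(A)$ is the conorm of a linear map $A$. A \emph{co-isometry} is a linear map with $AA^*=\id$.
\item $|Df|_\alpha$ is the $\alpha$-H\"older constant of $Df$, and $\|f\|_{\cC^{1+\alpha}}=\|f\|_{\cC^1}+|Df|_\alpha$.
\item $|\cdot|$ also denotes cardinality, length of a word and Lebesgue measure.
\end{itemize}

\subsection{Regular Cantor sets}
We use \cite[Definition 2.1]{NZ1} with slightly thickened pieces, which makes the conditions open.

\begin{definition}
Let $(\Sigma,\sigma)$ be a mixing one-sided subshift of finite type with at least two symbols. For each symbol $a$ let $G(a)\subset\R^d$ be a bounded connected open set, the closures being disjoint. A \emph{generator} is a $\cC^{1+\alpha}$ map $g$, defined near these closures, that embeds each $\overline{G(a)}$ with $m(Dg)>1$. We require that $\overline{G(b)}\subset g(G(a))$ if $(a,b)$ is admissible, and that $\overline{G(b)}\cap g(\overline{G(a)})=\emptyset$ otherwise. The \emph{regular Cantor set} generated by $g$ is $K(g)=\bigcap_{i\ge0}g^{-i}\big(\bigcup_aG(a)\big)$.
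\end{definition}

The inverse branches are $f_{ab}:G(b)\to G(a)$, and $\pi:\Sigma\to K(g)$ is the coding map. For a word $\ua$ followed by a given symbol, $f_\ua$ is the corresponding composition of branches. The branches contract uniformly. Hence, for $\theta\in\Sigma$ and uniformly small vectors $\omega_i$, the recursion
\begin{equation}\label{eq:rec}
y_i=f_{\theta_i\theta_{i+1}}(y_{i+1})+\omega_i,\qquad y_i\in G(\theta_i),
\end{equation}
has exactly one solution. The same holds for $\cC^1$ nearby generators, and the solution varies continuously, uniformly in $\theta$.

We let $\cG^r$ be the open subset of $\cC^r(\R^d,\R^d)$ formed by the generators with given pieces. With uniform $\cC^r$ convergence on compact sets, it is a Baire space. The sets $K(g),K(g')$ have $\cC^{1+\alpha}$ \emph{stable intersection} if $K(\hat g)\cap(K(\hat g')+t)\neq\emptyset$ for all $\hat g,\hat g'$ that are $\cC^{1+\alpha}$ close to $g,g'$ and all small $t$.

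\subsection{Lyapunov dimension}\label{sec:dim}
Let $\mu$ be an ergodic measure on $K=K(g)$ with entropy $h_\mu$ and Lyapunov exponents $0<\chi_1\le\dots\le\chi_d$. Its Lyapunov dimension is the largest $s\in[0,d]$ with
\[
\chi_1+\dots+\chi_{\lfloor s\rfloor}+(s-\lfloor s\rfloor)\chi_{\lfloor s\rfloor+1}\le h_\mu ,
\]
and $\dimL(K)>0$ is the supremum of these numbers over $\mu$. By the variational principle of \cite{CFH}, $\dimL(K)$ is the zero of the sub-additive pressure of the singular value function. That pressure is an infimum of continuous functions of $g$, so $\dimL$ is upper semicontinuous in the $\cC^1$ topology. By \cite{FS} (see also \cite{CPZ}),
\begin{equation}\label{eq:FS}
\dimHD(K)\le\dimB(K)\le\dimL(K).
\end{equation}

\subsection{Translating cylinders}
Fix $\Lambda\ge2$ such that all branches of $g$ satisfy $|f_{ab}(x)-f_{ab}(y)|\ge 2|x-y|/\Lambda$.

\begin{lemma}\label{lem:real}
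Let $r\ge2$ be an integer. Let $\omega=\omega^1+\omega^2+\omega^3:\Sigma\to\R^d$, where $\omega^j$ depends only on the first $n_j$ symbols and $|\omega^j|\le\Lambda^{-(r+1)n_j}$. If $n_*=\min n_j$ is large, there is a smooth map $\Omega$ with $\|\Omega\|_{\cC^r}=O(\Lambda^{-n_*})$, locally constant near $K(g-\Omega)$, with the following property. Let $\hat g$ be $\cC^1$ close enough to $g-\Omega$, let $\hat\pi$ be its coding map, and let $f^\sharp$ be the branches of $g^\sharp=\hat g+\Omega$. Then $y=\hat\pi+\omega$ satisfies
\begin{equation}\label{eq:model}
y(\theta)=f^\sharp_{\theta_0\theta_1}(y(\sigma\theta))+\omega(\theta)\qquad(\theta\in\Sigma).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:rec} there is a map $\tilde\pi$ with $\tilde\pi(\theta)=f_{\theta_0\theta_1}(\tilde\pi(\sigma\theta)+\omega(\sigma\theta))$. Let $c_0$ be the least distance between two pieces. We claim that $|\tilde\pi(\theta)-\tilde\pi(\bar\theta)|\ge c_0\Lambda^{-i}$ if $\theta$ and $\bar\theta$ first differ at index $i$. This is clear for $i=0$. For $i\geq1$, the values $\omega^j(\sigma\theta)$ and $\omega^j(\sigma\bar\theta)$ agree unless $n_j\ge i$. Hence
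\[
|\omega(\sigma\theta)-\omega(\sigma\bar\theta)|\le6\Lambda^{-n_*-i}\le \tfrac12c_0\Lambda^{-(i-1)},
\]
and the claim follows by induction.

The images under $\tilde\pi$ of the cylinders of length $n_j+1$ are thus $c_0\Lambda^{-n_j}$ apart. Mollifying the indicator functions of their $c_0\Lambda^{-n_j}/4$-neighborhoods, we get a smooth $\Omega^j$ that equals $\omega^j(\sigma\theta)$ near $\tilde\pi(\theta)$ and has $\cC^r$ norm $O(\Lambda^{rn_j}\Lambda^{-(r+1)n_j})$. Put $\Omega=\sum_j\Omega^j$. Then $(g-\Omega)\circ\tilde\pi=\tilde\pi\circ\sigma$, so $\tilde\pi$ is the coding map of $g-\Omega$.

For $\hat g$ close to $g-\Omega$ we still have $\Omega(\hat\pi(\theta))=\omega(\sigma\theta)$. Therefore $g^\sharp(\hat\pi(\theta))=y(\sigma\theta)$, which is \eqref{eq:model}.
\end{proof}

\subsection{Two probabilistic inequalities}

\begin{lemma}\label{lem:prob}
Attach independent random variables to the vertices of a finite bipartite graph of degree at most $D$. For each edge $e$, let $X_e\in[0,M]$ be a function of the variables at its ends. Then for $x>0$,
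\begin{gather*}
\bP\Big(\sum X_e>2\sum\bE X_e+DMx\Big)\le D\exp(-x),\\
\bP(\text{all }X_e=0)\le\exp\Big(-\frac1D\sum\bP(X_e>0)\Big).
\end{gather*}
\end{lemma}

\begin{proof}
By K\"onig's theorem the edges split into at most $D$ matchings, and along a matching the $X_e$ are independent. For the first bound, apply Markov's inequality on each matching, using $\bE\exp(X_e/M)\le\exp(2\bE X_e/M)$. For the second, use the matching on which $\sum\bP(X_e>0)$ is largest.
\end{proof}

\section{Leaves}\label{sec:leaves}

From here until the proof of Theorem \ref{thm:main} is complete, $g$ and $g'$ are as in that theorem. We fix an integer $r\ge2$, a number $H\ge2+\max\{|Dg|_\alpha,|Dg'|_\alpha\}$, and a constant $\Lambda$ that serves for both generators. Primes refer to $K'$.

\subsection{Choice of constants}\label{sec:const}
Take ergodic measures $\mu,\mu'$ with Lyapunov dimensions $s,s'$ such that $s+s'>d$. Pick a non-integer $s_0\in(d-s',s)$ and a small $\gamma>0$. Put
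\[
k=\lfloor s_0\rfloor,\quad k'=d-1-k,\quad \nu=s_0-k+\gamma/2,\quad \nu'=k+1-s_0+\gamma/2 .
\]
Then $\nu,\nu'\in(0,1)$, $\nu+\nu'=1+\gamma$, $k+\nu<s$ and $k'+\nu'<s'$. Write
\[
\chi=\chi_{k+1},\quad\chi'=\chi'_{k'+1},\quad v=\sum_{i\le k}\frac{\chi_i}{\chi},\quad v'=\sum_{i\le k'}\frac{\chi'_i}{\chi'},\quad\Delta=v+v'+1\le d .
\]
By construction,
\begin{equation}\label{eq:entropy}
h_\mu>(v+\nu)\chi,\qquad h_{\mu'}>(v'+\nu')\chi'.
\end{equation}

Choose $\kappa\in(0,\alpha/10]$ such that each ratio $\chi_i/\chi$ and $\chi_i'/\chi'$ either equals $1$ or differs from $1$ by at least $6\kappa$. Put
\[
c=\tfrac12\min\{\chi_1/\chi,\chi_1'/\chi'\},\qquad\beta=\min\{\kappa,\alpha c\}/(10d).
\]
Let $\tau>0$ be a small constant depending only on $d$. Let $C_0$ be an integer with
\begin{equation}\label{eq:C0}
C_0-2\ge\max\Big\{\frac{2\chi_d}{\chi},\ \frac{2\chi'_d}{\chi'},\ \frac{(r+1)\log\Lambda}{\min\{\chi,\chi'\}}\Big\}.
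\end{equation}
Define, in this order,
\begin{gather*}
C_1=(C_0+1)d+2,\qquad N=\lceil(C_1+1)/\gamma\rceil,\qquad C_2=C_0dN+2,\\
C_3=C_2+dN+2,\qquad J_0=C_2+C_3+d+7,\qquad J=\lceil(C_0J_0+1)/c\rceil,\\
L=\lceil9C_0(NJ+1)/\alpha\rceil,\qquad \eps_1=\beta/(100L).
\end{gather*}
Next we will fix a small $\eps$ and a large $n$, and put $\lambda=e^{-n}$. After that we fix a small $\zeta$. The last parameter, $Q$, appears in \S\ref{sec:letters} and tends to infinity. The letter $C$ denotes constants independent of $Q$. In this section and in the appendix they are also independent of $\eps,n,\zeta$.

\subsection{Elementary maps and steps}
Let $X,Y$ be two copies of $\R^d$, and let $Z=X\times Y$. Balls without a superscript lie in $Z$. The $i$-th coordinate of $X$ is called \emph{weak}, \emph{neutral} or \emph{strong} according as $\chi_i<\chi$, $\chi_i=\chi$ or $\chi_i>\chi$, and likewise in $Y$. This gives a splitting $Z=W\oplus E^{\rm n}\oplus E^{\rm s}$. We put $U=E^{\rm n}\oplus E^{\rm s}$ and $q=d-\dim W\ge1$.

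\begin{definition}\label{def:elem}
An \emph{elementary map} of $X$ is a map $h:B_{10}^X\to X$ with $\|h-D\|_{\cC^{1+\alpha}}<\zeta$. Here $D$ is linear, preserves the coordinate subspace belonging to each value $\chi_i$, and has singular values in $[e^{-\chi_i-\eps},e^{-\chi_i+\eps}]$ on it. Elementary maps of $Y$ are defined in the same way.

A \emph{step} of \emph{bias} $\vartheta\in\{0,\pm\beta/3\}$ is a product $F=f\times f'$ of compositions of $i$ and $i'$ elementary maps, where $|i-n/\chi|\le2$ and $|i'-(1+\vartheta)n/\chi'|\le2$.
\end{definition}

A step has the form $F=D+O_n(\zeta)$ in $\cC^{1+\alpha}$, where $D$ is linear and preserves the same coordinate subspaces. The singular values of $D$ on them are
\[
\lambda^{\chi_i/\chi+o(1)}\quad\text{and}\quad\lambda^{(1+\vartheta)\chi'_i/\chi'+o(1)},
\]
where $o(1)\to0$ as $\eps\to0$ and $n\to\infty$. We fix $\eps$ and $n$ so that these errors are much smaller than $\eps_1/d$, and so that $C\lambda^{\eps_1/10}<1$ for the finitely many constants $C$ of this section and the appendix. We also require \eqref{eq:entropy} to hold with the entropies decreased by $\eps$. Then we take $\zeta$ so small that the terms $O_n(\zeta)$ are negligible against all the powers of $\lambda$ and $\tau$ that occur. In particular,
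\begin{equation}\label{eq:rates}
m(D|_W)\ge\lambda^{1-4\kappa},\quad \lambda^{1+\kappa}\le m(D|_{E^{\rm n}})\le\|D|_{E^{\rm n}}\|\le\lambda^{1-\kappa},\quad\|D|_{E^{\rm s}}\|\le\lambda^{1+4\kappa}.
\end{equation}

\begin{lemma}\label{lem:step}
Let $F=f\times f'$ be a step of bias $\vartheta$.
\begin{enumerate}
\item $F(B_{10})\subset B_{1/2}$, and $F$ is $\lambda^c$-Lipschitz. If $B(z,\varrho)\subset B_{10}$, its image contains $B(F(z),\lambda^{C_0-1}\varrho)$.
\item The image under $f$ of a ball of radius $\varrho$ is covered by $\lambda^{v-k-\eps_1}$ balls of radius $\lambda\varrho$. For $f'$, $\lambda^{v'-k'-d|\vartheta|-\eps_1}$ balls suffice.
\item Let $\vartheta=0$. Write the difference of two points of $B^Y_{10}$ as $y_w+y_u$, where $y_w$ is the weak part. If $|y_u|\le\tau|y_w|+\varrho$, then the difference of their images under $f'$ satisfies the same inequality with $\lambda^{1-\eps_1}\varrho$ in place of $\varrho$. The same holds for $f$.
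\end{enumerate}
\end{lemma}

\begin{proof}
We have $F(z)-F(\bar z)=D(z-\bar z)+O_n(\zeta)|z-\bar z|$, which gives (1).

For (2), cover an ellipsoid as in \cite{DO}. The number of balls needed for $f$ is at most $C\prod_i\max\{1,\lambda^{\chi_i/\chi-1+o(1)}\}=C\lambda^{v-k+o(1)}$. A bias changes each factor by at most $\lambda^{-|\vartheta|}$.

For (3), let $a$ be the norm of $D$ on the non-weak part of $Y$. The conorm on the weak part is at least $4a$. The new difference $\tilde y$ therefore satisfies
\[
|\tilde y_u|-\tau|\tilde y_w|\le2a|y_u|-2a\tau|y_w|\le2a\varrho\le\lambda^{1-\eps_1}\varrho.\qedhere
\]
\end{proof}

\subsection{Leaves and their pull-backs}
A $d$-form $\xi$ on $Z$ splits as $\sum_i\xi_i$, where $\xi_i$ is a combination of the forms $dx_I\wedge dy_{I'}$ with $|I|=i$ and $|I'|=d-i$. Call the pair $(I,I')$ \emph{top} if it contains all weak coordinates and no strong one. Top pairs exist for $i=k$ and for $i=k+1$. Let $\xi_i^{\rm top}$ be the part of $\xi_i$ carried by top pairs.

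\begin{definition}
A \emph{leaf} is a set $S=\{\Phi=0\}\subset W\times B_4^U$ that meets $B_3$, where
\[
\Phi(w,u)=(w-\varphi(u),\psi(u))\in W\times\R^q
\]
has the following two properties.
\begin{itemize}
\item The quantities $\|D\varphi\|$, $|D\varphi|_\alpha$, $\|D\psi-A\|$ and $|D\psi|_\alpha$ are at most $\tau$, for some co-isometry $A:U\to\R^q$ vanishing on $E^{\rm s}$.
\item At each point of $S$, the conormal form $\xi=d\Phi_1\wedge\dots\wedge d\Phi_d$ satisfies
\begin{equation}\label{eq:cone}
\xi_i\neq0\quad\text{and}\quad\|\xi_i-\xi_i^{\rm top}\|\le\tau\|\xi_i\|\qquad(i=k,k+1).
\end{equation}
\end{itemize}
The \emph{slope} of $S$ at that point is $\|\xi_{k+1}\|/\|\xi_k\|$.
\end{definition}

The derivative $D\Phi$ is within $2\tau$ of the constant co-isometry $(w,u)\mapsto(w,Au)$, whose kernel we denote by $E_S$. So $S$ is a $1$-Lipschitz graph over a subset of the $d$-plane $E_S$, and its unit conormal form is $\alpha$-H\"older with constant $C$. Moreover,
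\begin{equation}\label{eq:dist}
\dist(z,S)\le2|\Phi(z)|\qquad\text{if }z\in B_2\text{ and }|\Phi(z)|\le1/10 .
\end{equation}

The next lemma shows that the slope alone controls the size of the two relevant components.

\begin{lemma}\label{lem:logc}
If the slope at a point lies in $[R^{-1},R]$, then $\|\xi_k\|$ and $\|\xi_{k+1}\|$ are at least $C^{-1}R^{-d}\|\xi\|$ there.
\end{lemma}

\begin{proof}
Normalize $\xi$, and let the rows of $(M_X,M_Y)$ be an orthonormal basis of the normal space. By the Cauchy--Binet formula,
\[
\sum_i\|\xi_i\|^2x^i=\det(xM_XM_X^*+M_YM_Y^*)=\prod_j(1-p_j+p_jx),
\]
where $p_j\in[0,1]$ are the eigenvalues of $M_XM_X^*$. Hence the sequence $\|\xi_i\|$ is log-concave and has no internal zeros. Its consecutive ratios are therefore at most $R$ from index $k$ upwards, and at least $R^{-1}$ from index $k+1$ downwards.
\end{proof}

\begin{proposition}[Pull-back]\label{prop:graph}
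Let $S=\{\Phi=0\}$ be a leaf and $F$ a step of bias $\vartheta$ such that $F(B_3)$ meets $S$. Then $F^*S:=F^{-1}(S)\cap(B_5^W\times B_4^U)$ is a leaf $\{\tilde\Phi=0\}$, and:
\begin{enumerate}
\item $F$ is $\lambda^{1-2\kappa}$-Lipschitz on $F^*S$;
\item $|\tilde\Phi(z)|\le\lambda^{-1-2\kappa}|\Phi(F(z))|$ for all $z\in B_4$;
\item if $z\in F^*S$ and $\xi$ is the conormal form of $S$ at $F(z)$, then up to factors $\lambda^{\pm\eps_1/2}$,
\[
\frac{\|(F^*\xi)_k\|}{\|\xi_k\|}=\lambda^{v+(1+\vartheta)(v'+1)},\qquad
\frac{\|(F^*\xi)_{k+1}\|}{\|\xi_{k+1}\|}=\lambda^{v+1+(1+\vartheta)v'}.
\]
\end{enumerate}
\end{proposition}

The proof is a graph transform and is given in Appendix \ref{app}.

\section{Horseshoes in Lyapunov charts}\label{sec:horse}

Call a pair of generators $(g^\sharp,g'^\sharp)$ \emph{admissible} if its derivatives have H\"older constants at most $H$ and it is close enough to $(g,g')$ in $\cC^1$. The required closeness will be increased finitely many times. A \emph{loop} at a symbol $a_*$ is an admissible word that begins with $a_*$ and can be followed by $a_*$.

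\subsection{Charts and loops}

\begin{proposition}\label{prop:charts}
Let $z_0\in K\cap K'$ and $\delta_0>0$. There are a symbol $a_*$, an affine chart $\Theta:B^X_{10}\to G(a_*)$, a word $\uu$ that can be followed by $a_*$, and a set $\cA_0$ of loops at $a_*$ of a common length $\ell_0$; there are corresponding objects for $K'$; and there are $T\in\SO(d)$ with $\|T-\id\|<\delta_0$ and $M\in\GL(d,\R)$, such that the following holds for every admissible pair.
\begin{enumerate}
\item The images of $f^\sharp_\uu\circ\Theta$ and $f'^\sharp_{\uu'}\circ\Theta'$ lie in $B(z_0,\delta_0)$.
\item $\lfloor|\cA_0|/2\rfloor\ge e^{(h_\mu-\eps)\ell_0}$. For $\ua\in\cA_0$, the map $\Theta^{-1}\circ f^\sharp_\ua\circ\Theta$ is a composition of $\ell_0$ elementary maps, even with $\zeta/2$ in place of $\zeta$. The same holds for $K'$.
\item The derivative of
\[
\Psi^\sharp(x,y)=M\big(f^\sharp_\uu(\Theta x)-Tf'^\sharp_{\uu'}(\Theta'y)\big)
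\]
has singular values in $[1/2,2]$ on $B_{10}$. Each level set of $\Psi^\sharp$ that meets $B_3$ cuts $B^W_5\times B_4^U$ in a leaf. The slopes of these leaves lie in a fixed compact subset of $(0,\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Charts.} Lift $\mu$ to the two-sided shift. By the Oseledets--Pesin reduction theorem \cite[Theorem S.2.10]{KM}, a tempered measurable change of basis $\mathsf C(\theta)$ makes the derivative cocycle block diagonal, with singular values $e^{\chi_i\pm\eps/2}$ on the blocks. By the tempering lemma \cite[Lemma S.2.12]{KM}, there is a measurable function
\[
\varpi(\theta)\ge\max\{1,\|\mathsf C(\theta)\|,\|\mathsf C(\sigma^{-1}\theta)^{-1}\|\}^{3/\alpha}
\]
with $|\log\varpi\circ\sigma-\log\varpi|\le\eps/2$. Put $P=\mathsf C/\varpi$. Then $\|P\|\le1$ and $\|P(\theta)^{-1}\|\|P(\sigma\theta)\|^{1+\alpha}\le2$, and
\[
D(\theta)=P(\theta)^{-1}Df_{\theta_0\theta_1}(\pi\sigma\theta)P(\sigma\theta)
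\]
is a linear map as in Definition \ref{def:elem}.

For small $\rho>0$ let $\Theta_\theta(x)=\pi(\theta)+\rho P(\theta)x$. The map $\Theta_\theta^{-1}\circ f_{\theta_0\theta_1}\circ\Theta_{\sigma\theta}$ fixes $0$ and has derivative $D(\theta)$ there. The H\"older constant of its derivative is $O(\rho^\alpha)$, uniformly in $\theta$. This last bound also holds for the branches of admissible generators.

Almost every $\theta$ has the property that, for all $i$, the triple $(\theta_i,\pi(\sigma^i\theta),P(\sigma^i\theta))$ lies in the support of its distribution under $\mu$. Fix such a $\theta$, and a $\theta'$ for $K'$.

\emph{The rotation.} By mixing, there is a word $\uu_0$, followed by $\theta_0$, such that $f_{\uu_0}(G(\theta_0))\subset B(z_0,\delta_0/2)$. Put $A_0=Df_{\uu_0}(\pi\theta)P(\theta)$, and define $A_0'$ likewise. Let $\xi^T$ be the conormal form of the plane $\{A_0x=TA_0'y\}$.

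The coefficient of $\xi^T$ at a pair $(I,I')$ is a real analytic function of $T\in\SO(d)$. It is nonzero when $T$ maps $A_0'\R^{I'}$ onto the orthogonal complement of $A_0\R^I$. Since $\SO(d)$ is connected, we can fix $T$ with $\|T-\id\|<\delta_0$ such that $\xi^T_k$ and $\xi^T_{k+1}$ both have nonzero top parts.

\emph{Entering the cones.} Let $i,i'\to\infty$ with $|i\chi-i'\chi'|\le\chi'$. Pull $\xi^T$ back by the product of $D(\theta)\cdots D(\sigma^{i-1}\theta)$ and its analogue for $K'$. This map preserves bidegrees, and it preserves the top and non-top parts. The top pairs are exactly those with the smallest total exponent, up to a bounded error, and the other pairs lose by at least $5\kappa i\chi$.

So for large $i$ the resulting form satisfies \eqref{eq:cone} with $\tau/2$. Also, every limit of the normalized forms is decomposable and carried by top pairs. Such a limit is conormal to a plane $\{w=0,\ Au=0\}$, with $A$ a co-isometry vanishing on $E^{\rm s}$. Hence for large $i$ the pulled-back plane is
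\begin{equation}\label{eq:plane}
\{w-A_1u=0,\ A_2u=0\},\qquad\|A_1\|\le\tau/4,\quad\|A_2-A\|\le\tau/4 .
\end{equation}
Fix such $i,i'$. Put $\theta^*=\sigma^i\theta$, $a_*=\theta_i$, $\uu=\uu_0\theta_0\dots\theta_{i-1}$ and $\Theta=\Theta_{\theta^*}$, and do the same for $K'$.

Choose $M$, of order $\rho^{-1}$, so that for the pair $(g,g')$ the derivative of $\Psi^\sharp$ at $0$ is the linear map in \eqref{eq:plane}. We have $|D\Psi^\sharp|_\alpha=O(\rho^\alpha)$ uniformly over admissible pairs. Fix $\rho$ small. Solving the first equation for $w$ by the implicit function theorem gives (3), and (1) is clear.

\emph{Loops.} Let $\Sigma_*$ be the set of sequences with $0$-th symbol $a_*$ at which $\pi$ and $P$ are very close to their values at $\theta^*$. It has positive measure. By the ergodic theorem there are arbitrarily large $\ell_0$ with $\mu(\Sigma_*\cap\sigma^{-\ell_0}\Sigma_*)\ge\mu(\Sigma_*)^2/2$. By the Shannon--McMillan--Breiman theorem, for large $\ell_0$ this intersection meets at least $e^{(h_\mu-\eps/2)\ell_0}$ cylinders of length $\ell_0$. Let $\cA_0$ be the set of their words.

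For each of these words, pick a sequence $\bar\theta$ in the corresponding part of the intersection. Factor the branch through the charts $\Theta_{\sigma^j\bar\theta}$ for $0<j<\ell_0$, using $\Theta$ at both ends. The changes of chart at the ends are as close to the identity as we wish. Only finitely many charts are involved, so (2) holds for all admissible pairs.
\end{proof}

\subsection{Letters}\label{sec:letters}
Choose $\cA_1\subset\cA_0$ with $\lfloor|\cA_0|/2\rfloor$ elements, and a loop $\uc\in\cA_1$. Take $j_0$ with $j_0\ell_0>|\uu|$ and $\ell_0|\cA_1|^{j_0+1}<|\cA_0|^{j_0}$. By counting, some word $\ue\in\cA_0^{j_0}$ occurs at no position of any concatenation of loops from $\cA_1$.

Let $Q=\lambda^{-p}$, where $p$ is a large integer. \emph{All statements from now on are for $Q$ large enough.} Fix a multiple $\ell$ of $\ell_0$ with $\ell\chi=\log Q+O(1)$. A \emph{letter} of $K$ is a word of length $\ell$ of the form
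\[
\uc^{3j_0}\,\ue\,\uc^{j_0}\,\ua_1\ua_2\cdots,\qquad\ua_i\in\cA_1 .
\]
By \eqref{eq:entropy}, we can select $NJ$ disjoint sets $\cA^1,\dots,\cA^{NJ}$ of letters, each with $\lceil Q^{v+\nu}\rceil$ elements. We discard the other letters. For $K'$ we do the same, with length $\ell'$ and sets of $\lceil Q^{v'+\nu'}\rceil$ letters.

\begin{lemma}\label{lem:marker}
Let $\theta$ consist of $\uu$, then at least $4j_0$ copies of $\uc$, then any concatenation of letters and copies of $\uc$. A letter occurs in $\theta$ only at the displayed positions.
\end{lemma}

\begin{proof}
Put $l=|\ue|$. A letter starting inside $\uu$ would place $\ue$ inside the initial run of $\uc$'s, which is impossible. After $\uu$, each occurrence of $\ue$ overlaps a displayed copy and lies in the surrounding word $\uc^{j_0}\ue\,\uc^{j_0}$. So the starting points of these occurrences form identical clusters of diameter less than $2l$, one for each displayed letter.

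In every letter, the first occurrence of $\ue$ starts at the same offset $o>2l$. If a letter occurs at position $x$, then $\ue$ starts at $x+o$ and nowhere in $[x,x+o)$. Thus $x+o$ is the first point of a cluster, and $x$ is the beginning of a displayed letter.
\end{proof}

For a pair $\ba=(\ua,\ua')$ of concatenations of loops, put
\[
F_\ba=(\Theta^{-1}f_\ua\Theta)\times(\Theta'^{-1}f'_{\ua'}\Theta').
\]
Besides pairs of letters we use three \emph{padding pairs}, one for each $\vartheta\in\{0,\pm\beta/3\}$. Such a pair consists of the power of $\uc$ of length $\ell$ and a power of $\uc'$ of length $(1+\vartheta)\ell'+O(1)$. We write $R_\vartheta$ for its map.

\begin{definition}
Let $\ba$ be a pair of letters or a padding pair. A \emph{letter map} of type $\ba$ is a product of compositions of $|\ua|$ and $|\ua'|$ elementary maps that is $Q^{-3L}$-close in $\cC^0$ to $F_\ba+\omega$, for some $\omega\in Z$ with $|\omega|\le Q^{-1}$. A \emph{word map} of length $j$, where $1\le j\le L$, is a composition of $j$ letter maps.
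\end{definition}

Cutting both factors into $p$ nearly equal parts, we see that a letter map is a composition of $p$ steps of equal bias. The bias is $0$ for a pair of letters. By Proposition \ref{prop:charts}(2), the maps $F_\ba+\omega$ are letter maps, and so are their analogues for admissible pairs.

\section{Geometry of word maps}\label{sec:words}

The \emph{tilt} of a leaf $S$ is the function $\iota_S=\log_Q(\text{slope})$ on $S$. By Lemma \ref{lem:logc},
\begin{equation}\label{eq:minor}
\|\xi_k\|,\ \|\xi_{k+1}\|\ge C^{-1}Q^{-2d\beta}\|\xi\|\qquad\text{where }|\iota_S|\le2\beta .
\end{equation}

\begin{lemma}\label{lem:word}
Let $F=f\times f'$ be a word map of length $j$.
\begin{enumerate}
\item $F(B_{10})\subset B_{1/2}$, and $F$ is $Q^{-cj}$-Lipschitz. If $B(z,\varrho)\subset B_{10}$, its image contains $B(F(z),Q^{-(C_0-1)j}\varrho)$.
\item If $F(B_3)$ meets a leaf $S$, then $F^*S$ is a leaf. Its tilt differs by at most $j\eps_1$ from $\iota_S\circ F$ plus the sum of the biases of the letter maps. If $|\iota_S|\le2\beta$, the tilt of $F^*S$ has oscillation at most $\beta/3$.
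\item If at most one letter map is biased, then $f(B^X_3)$ and $f'(B^Y_3)$ are covered by $Q^{j(k-v)+1/4}$ and $Q^{j(k'-v')+1/4}$ balls of radius $Q^{-j}$, respectively. So $F(B_3)$ is covered by $Q^{j(d-\Delta)+1/2}$ balls of radius $2Q^{-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Iterate Lemma \ref{lem:step} and Proposition \ref{prop:graph}. For the oscillation, note that the unit conormal form varies by at most $CQ^{-\alpha c}$ on $S\cap F(B_{10})$. Since $2d\beta<\alpha c$, \eqref{eq:minor} shows that $\iota_S$ varies by $o(1)$ there. The remaining error is $2j\eps_1\le\beta/50$.
\end{proof}

\subsection{Mature leaves}
A leaf is \emph{mature} if it is the pull-back of a leaf by a word map of length $L$. Pull-backs of mature leaves by word maps are mature. The next lemma is where the H\"older bound is essential. Put
\[
\delta=Q^{-3C_0(NJ+1)}.
\]

\begin{lemma}\label{lem:net}
The mature leaves can be partitioned into at most $Q^C$ classes so that, for $S$ and $\hat S$ in the same class, every point of $S\cap B_2$ is within $\delta$ of $\hat S$.
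\end{lemma}

\begin{proof}
Write $S=F^*S^0$ with $F$ of length $L$, and pick $z^0\in F(S)$. Record the types of the $L$ letter maps. Record also, with precision $Q^{-3L}$, their translations, the point $z^0$ and the plane $T_{z^0}S^0$. There are at most $Q^C$ records.

Suppose $\hat S=\hat F^*\hat S^0$ has the same record as $S$, and let $z\in S\cap B_2$. Then $\|F-\hat F\|_{\cC^0}\le CQ^{-3L}$. By Proposition \ref{prop:graph}(1), $|F(z)-z^0|\le\varrho:=CQ^{-(1-2\kappa)L}$. So $F(z)-z^0$ is within $C\varrho^{1+\alpha}$ of $T_{z^0}S^0$. Comparing with the data of $\hat S^0$, we find that its defining map satisfies $|\hat\Phi^0(\hat F(z))|\le C\varrho^{1+\alpha}$. By Proposition \ref{prop:graph}(2), the defining map of $\hat S$ satisfies
\[
|\hat\Phi(z)|\le CQ^{(1+2\kappa)L}\varrho^{1+\alpha}\le CQ^{-(\alpha-6\kappa)L}\le CQ^{-2\alpha L/5}.
\]
Now use \eqref{eq:dist} and the definition of $L$.
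\end{proof}

\subsection{Probability of meeting a leaf}

\begin{lemma}\label{lem:hit}
Let $S$ be a leaf with $|\iota_S|\le2\beta$, let $F=f\times f'$ be a word map of length $j$ without biased letter maps, and let $0<\varrho\le Q^{-1}$. The probability that $F(B_3)+\omega$ meets $S$ is at most
\begin{enumerate}
\item $Q^{-j\Delta+1}\varrho^{-d}$, if $\omega$ is uniform in $B^X_\varrho\times B_\varrho^Y$;
\item $Q^{-j(v+1)+d+1}\varrho^{-d}$, if $\omega$ is uniform in $B^X_\varrho\times\{0\}$;
\item $Q^{-j(v'+1)+d+1}\varrho^{-d}$, if $\omega$ is uniform in $\{0\}\times B^Y_\varrho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $S$ is a Lipschitz graph, a translated ball of radius $2Q^{-j}$ meets it with probability at most $C(Q^{-j}/\varrho)^d$. With Lemma \ref{lem:word}(3) this gives (1).

We prove (2); the proof of (3) is symmetric. All possible intersection points lie in a set of diameter $CQ^{-c}$. Let $E$ and $\xi$ be the tangent plane and the unit conormal form of $S$ at one of them. Any two such points satisfy
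\begin{equation}\label{eq:flat}
\dist(z-\bar z,E)\le CQ^{-\alpha c}|z-\bar z| .
\end{equation}
Let $(I,I')$ index the largest coefficient of $\xi_{k+1}$. By \eqref{eq:cone} it is a top pair, so $\R^{I'}$ contains the weak subspace of $Y$.

Let $O$ be a linear map of $Y$ with $\|O-\id\|\le\tau$. Evaluate $\xi$ on the standard basis of $\R^I$ together with the image under $O$ of the standard basis of $\R^{I'}$. Only $\xi_{k+1}$ contributes, and the result has modulus at least $C^{-1}\|\xi_{k+1}\|$ because $\tau$ is small. Thus the orthogonal projection $\R^I\times O\R^{I'}\to E^\perp$, which has norm at most $1$, has determinant at least $C^{-1}Q^{-2d\beta}$ by \eqref{eq:minor}. Hence
\begin{equation}\label{eq:transv}
|z|\le CQ^{2d\beta}\dist(z,E)\qquad\text{for }z\in\R^I\times O\R^{I'} .
\end{equation}

Fix one ball of the cover of $f(B^X_3)$ and one coset of $\R^I$ in $X$. Suppose $\omega,\bar\omega$ lie in this coset, and that $z=(x+\omega,y)$ and $\bar z=(\bar x+\bar\omega,\bar y)$ belong to $S$, with $x,\bar x$ in the ball and $y,\bar y\in f'(B^Y_3)$. By Lemma \ref{lem:step}(3), $y-\bar y$ is within $CQ^{-j+\beta}$ of a vector $y^1$ with $|y^1_u|\le\tau|y^1_w|$. Such a vector lies in $O\R^{I'}$ for a suitable $O$ as above.

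So $z-\bar z$ is within $CQ^{-j+\beta}$ of $(\omega-\bar\omega,y^1)$. Since $2d\beta<\alpha c$, \eqref{eq:flat} and \eqref{eq:transv} give $|\omega-\bar\omega|\le Q^{1-j}$. By Fubini's theorem, each ball contributes probability at most $C(Q^{1-j}/\varrho)^{k+1}$. There are $Q^{j(k-v)+1/4}$ balls, and (2) follows.
\end{proof}

\subsection{Pencils of leaves}
Let $F$ be a word map of length $j$ with at most one biased letter map. A \emph{pencil} for $F$ is a $\cC^1$ map $\Psi$ from a ball containing $F(B_3)$ to $\R^d$ with two properties. First, $D\Psi$ has singular values in $[1/2,2]$. Second, for each $t\in\cT:=\Psi(F(B_3))$, the level set $\{\Psi=t\}$ is the trace on that ball of $S^t-\omega_t$, where $S^t$ is a leaf with $|\iota_{S^t}|\le2\beta$ and $F+\omega_t$ is a word map. We write $S_t=(F+\omega_t)^*S^t$.

\begin{lemma}\label{lem:pencil}
For a pencil, $|\cT|\le Q^{-j\Delta+1}$. For $z\in B_1$ and $0<\varrho\le1$,
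\[
|\{t\in\cT:\dist(z,S_t)\le\varrho\}|\ge Q^{-j\Delta-1}\varrho^d .
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{lem:word}(3). The Jacobian of $\Psi\circ F$ is $\|F^*\xi\|$, where $\xi=d\Psi_1\wedge\dots\wedge d\Psi_d$. By Proposition \ref{prop:graph}(3) and \eqref{eq:minor},
\[
\|F^*\xi\|\ge\|(F^*\xi)_k\|\ge C^{-1}Q^{-j\Delta-3d\beta}\ge Q^{-j\Delta-1/2}.
\]
In $B_3$ the level sets of $\Psi\circ F$ are the leaves $S_t$. Each has $d$-volume at most $C\varrho^d$ in $B(z,\varrho)$. The coarea formula on this ball gives the second bound.
\end{proof}

Small translations of a single leaf form pencils, as follows. Put
\[
\eta=Q^{-C_0NJ_0}.
\]
Let $S=\{\Phi=0\}$ satisfy $|\iota_S|\le2\beta$. Suppose that $F(B_3)\subset B(z_1,\eta/2)$ with $\dist(z_1,S)\le\eta$, and that $F+\omega$ is a word map for $|\omega|\le8\eta$. Fix $\omega_0\in E_S$ with $|\omega_0|\le\eta$. For $z\in B(z_1,\eta/2)$, let $\Psi(z)$ be the small vector $t\in E_S^\perp$ with $\Phi(z+\omega_0+t)=0$. Then $|t|\le2\eta$, and $\Psi$ is a pencil with $S^t=S$ and $\omega_t=\omega_0+t$.

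Integrating over $\omega_0$ gives the following rule.
\begin{equation}\label{eq:rule}
\parbox{0.86\textwidth}{If in each of these pencils $S_t$ has a given property for a set of $t$ of measure at least $x$, then $(F+\omega)^*S$ is defined and has that property with probability at least $C^{-1}x\eta^{-d}$, for $\omega$ uniform in $B^X_{4\eta}\times B^Y_{4\eta}$.}
\end{equation}

\section{A recurrent set of leaves}\label{sec:rec}

A \emph{block} of level $i\in\{1,\dots,J\}$ is a word in $\cA^{(i-1)N+1}\times\dots\times\cA^{iN}$. A \emph{prefix} is a sequence of blocks of levels $1,\dots,J_0$. A \emph{full word} is a sequence of blocks of levels $1,\dots,J$. The same terms are used for $K'$. Put
\[
\Gamma=Q^{\gamma N}\ge Q^{C_1+1}.
\]
The number of pairs of sequences of blocks of $j$ given levels lies between $\Gamma^jQ^{jN\Delta}$ and twice this number.

We perturb in three rounds, attaching a vector first to each letter, then to each block, then to each prefix. Vectors for $K$ lie in $X$ and vectors for $K'$ lie in $Y$. A pair $\ba$ thus receives a vector $\omega_\ba\in Z$.
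\begin{itemize}
\item $F^{(1)}$ denotes compositions of the maps $F_\ba+\omega_\ba$ over pairs of letters.
\item $F^{(2)}$ denotes compositions of the maps $F^{(1)}_\ba+\omega_\ba$ over pairs of blocks.
\item $F^{(3)}_\ba=F^{(2)}_\ba+\omega_\bb$, for a pair $\ba$ of full words with pair of prefixes $\bb$.
\end{itemize}
The vectors of the three rounds will have sizes at most $Q^{-C_0}$, $Q^{-C_0N}$ and $4\eta$, so all these maps are word maps.

For $0\le i\le NJ$, let $\cS_i$ be the set of mature leaves with $|\iota|\le3\beta/2+i\eps_1$. This bound is less than $2\beta$. Pull-back by an unbiased letter map sends $\cS_i$ into $\cS_{i+1}$. The sets $\cS_i$ and the classes of Lemma \ref{lem:net} do not depend on the chosen vectors.

\subsection{First round: bounded degrees}

\begin{proposition}\label{prop:one}
The vectors of the letters can be chosen so that the following holds for every level $i$ and every $S\in\cS_{(i-1)N}$. The bipartite graph formed by the pairs $\ba$ of blocks of level $i$ with $F^{(1)}_\ba(B_{5/2})\cap S\ne\emptyset$ has degree at most $Q^{C_1}$.
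\end{proposition}

\begin{proof}
Choose the vectors independently and uniformly in the balls of radius $Q^{-C_0}$. Fix $i$. A \emph{$j$-tail} consists of the last $j$ letters of a block of level $i$. Put $\varrho_j=3-j/(2N)$. Let $M_j$ be the maximum, over $S\in\cS_{iN-j}$ and $j$-tails $\ua'$ of $K'$, of the number of $j$-tails $\ua$ of $K$ such that $F^{(1)}_{(\ua,\ua')}(B_{\varrho_j})$ meets $S$. Put $M_0=1$.

Condition on all vectors except those of the letters in $\cA^{iN-j+1}$. This determines $M_{j-1}$. In each class that meets $\cS_{iN-j}$, choose a representative $S_*\in\cS_{iN-j}$.

Fix $S_*$ and $\ua'$. For a letter $a\in\cA^{iN-j+1}$, let $X_a$ count the $j$-tails $\ua$ that begin with $a$ and for which $F^{(1)}_{(\ua,\ua')}(B_{\varrho_{j-1}})$ meets $S_*$. The $X_a$ are independent. Pulling $S_*$ back by the first letter map shows that $X_a\le M_{j-1}$. By Lemma \ref{lem:hit}(2), and since $\nu<1$,
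\[
\sum_a\bE X_a\le2Q^{j(v+\nu)}Q^{-j(v+1)+d+1+C_0d}\le2Q^{C_1-1}.
\]
Apply Lemma \ref{lem:prob} with $D=1$ and $x=(\log Q)^2$. There are only $Q^C$ choices of $S_*$ and $\ua'$. So, with probability tending to $1$, all the sums $\sum X_a$ are at most $4Q^{C_1-1}+(\log Q)^2M_{j-1}$.

If the image of $B_{\varrho_j}$ meets some leaf in the class of $S_*$, then the image of $B_{\varrho_{j-1}}$ meets $S_*$, by Lemmas \ref{lem:net} and \ref{lem:word}(1). Hence
\[
M_j\le4Q^{C_1-1}+(\log Q)^2M_{j-1}.
\]
It follows that $M_N\le Q^{C_1}$ with probability tending to $1$. The degrees on the other side are bounded in the same way, using Lemma \ref{lem:hit}(3). There are only $J$ levels, so one choice works for all of them.
\end{proof}

Fix these vectors. By Lemma \ref{lem:word}(1), for a pair of blocks $\ba$ we have
\begin{equation}\label{eq:absorb}
F^{(1)}_\ba(B_2)+\omega\subset F^{(1)}_\ba(B_{5/2})\qquad\text{if }|\omega|\le2Q^{-C_0N}.
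\end{equation}

\subsection{Second round: no concentration}

\begin{proposition}\label{prop:two}
The vectors of the blocks can be chosen so that the following holds for $1\le j\le J$ and every $S\in\cS_{(J-j)N}$. At most $\Gamma^jQ^{C_2}$ pairs $\ba$ of sequences of blocks of levels $J-j+1,\dots,J$ satisfy $F^{(2)}_\ba(B_1)\cap S\ne\emptyset$.
\end{proposition}

\begin{proof}
Choose the vectors independently and uniformly in the balls of radius $Q^{-C_0N}$. Put $\varrho_j=2-j/(2J)$. Let $M_j$ be the maximal count in the statement with $B_{\varrho_j}$ in place of $B_1$, and put $M_0=1$.

Condition on the vectors of levels above $J-j+1$, and fix a class representative $S_*\in\cS_{(J-j)N}$. For a pair $e$ of blocks of level $J-j+1$, let $X_e$ count the pairs $\ba$ that begin with $e$ and for which $F^{(2)}_\ba(B_{\varrho_{j-1}})$ meets $S_*$. As before, $X_e\le M_{j-1}$. By \eqref{eq:absorb}, $X_e$ vanishes unless $e$ is an edge of the graph of Proposition \ref{prop:one}. By Lemma \ref{lem:hit}(1),
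\[
\sum_e\bE X_e\le2\Gamma^jQ^{jN\Delta}Q^{-jN\Delta+1+C_0Nd}=2\Gamma^jQ^{C_2-1}.
\]
Apply Lemma \ref{lem:prob} with $D=Q^{C_1}$ and $x=(\log Q)^2$, and take a union bound over the classes. With probability tending to $1$,
\[
M_j\le4\Gamma^jQ^{C_2-1}+Q^{C_1}(\log Q)^2M_{j-1}.
\]
Since $\Gamma\ge Q^{C_1+1}$, induction gives $M_j\le\Gamma^jQ^{C_2}$.
\end{proof}

Fix these vectors as well.

\subsection{Rich leaves}
Let $\fm(S,\varrho)$ be the proportion of pairs $\ba$ of full words with $\dist(F^{(2)}_\ba(0),S)\le\varrho$. By the choice of $J$, each set $F^{(2)}_\ba(B_3)$ has diameter at most $6Q^{-cNJ}<\eta/2$. So the rule \eqref{eq:rule} applies to every pair counted by $\fm(S,\eta)$.

\begin{definition}
A leaf $S$ is \emph{centered} if $|\iota_S|\le\beta$ and $\iota_S$ has oscillation at most $\beta/3$. It is \emph{rich} if it is mature and centered and $\fm(S,\eta)\ge Q^{-3}\eta^d$. It is \emph{heavy} if $\fm(S,\eta/2)\ge Q^{-3}\eta^d$.
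\end{definition}

\begin{lemma}\label{lem:heavy}
Every $S\in\cS_0$ satisfies $\fm(S,\eta)\le Q^{C_3}\eta^d$. If all the leaves $S_t$ of a pencil for a word map of length $j$ lie in $\cS_0$, then
\[
|\{t\in\cT:S_t\text{ is heavy}\}|\ge Q^{-j\Delta-C_3-2}.
\]
\end{lemma}

\begin{proof}
Let $\omega$ be uniform in $B^X_{4\eta}\times B^Y_{4\eta}$, and count the pairs $\ba$ of full words for which $F^{(2)}_\ba(B_1)+\omega$ meets $S$. By Lemma \ref{lem:pencil} and \eqref{eq:rule}, each pair counted by $\fm(S,\eta)$ does so with probability at least $C^{-1}Q^{-NJ\Delta-1}\eta^{-d}$. So the expected count is at least $C^{-1}Q^{-1}\Gamma^J\fm(S,\eta)\eta^{-d}$.

On the other hand, fix $\omega$ and the first pair of blocks, pull $S$ back, and apply Proposition \ref{prop:two}. The count is at most $2\Gamma Q^{N\Delta}\cdot\Gamma^{J-1}Q^{C_2}$. Comparing the two bounds proves the first assertion.

For the second, Lemma \ref{lem:pencil} gives
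\[
\int_\cT\fm(S_t,\eta/2)\,dt\ge2^{-d}Q^{-j\Delta-1}\eta^d .
\]
The leaves that are not heavy contribute at most $|\cT|Q^{-3}\eta^d\le Q^{-j\Delta-2}\eta^d$. On the others the integrand is at most $Q^{C_3}\eta^d$.
\end{proof}

\subsection{Third round: recurrence}

\begin{proposition}[Recurrence]\label{prop:three}
The vectors of the prefixes can be chosen so that the following holds. For every rich leaf $S$ there are a pair $\ba$ of full words and $\vartheta=\pm\beta/3$ such that $\hat F^*S$ is defined and rich for every word map $\hat F$ that has the same types as $F=F_\ba^{(3)}\circ R_\vartheta$ and is $\delta$-close to $F$ in $\cC^0$.
\end{proposition}

\begin{proof}
Choose the vectors independently and uniformly in the balls of radius $4\eta$. In each class that contains a rich leaf, choose a rich representative $S_*$. Fix $S_*$ and $\vartheta=\pm\beta/3$. Let $\mathcal E_\ba$ be the event that $(F^{(3)}_\ba\circ R_\vartheta)^*S_*$ is defined and heavy. By Lemma \ref{lem:word}(2), all such pull-backs lie in $\cS_0$.

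Since $S_*$ is rich, at least $\Gamma^JQ^{NJ\Delta-3}\eta^d$ pairs $\ba$ are counted by $\fm(S_*,\eta)$. For each of them, Lemma \ref{lem:heavy} and \eqref{eq:rule} give
\[
\bP(\mathcal E_\ba)\ge C^{-1}Q^{-(NJ+1)\Delta-C_3-2}\eta^{-d}.
\]
Hence $\sum_\ba\bP(\mathcal E_\ba)\ge\Gamma^JQ^{-C_3-d-6}$.

For a pair $\bb$ of prefixes, let $X_\bb$ be the indicator function of the union of the events $\mathcal E_\ba$ with $\ba$ beginning with $\bb$. It depends only on $\omega_\bb$. Pull $S_*$ back by $F^{(2)}_\bb+\omega_\bb$ and apply Proposition \ref{prop:two}. This shows that at most $\Gamma^{J-J_0}Q^{C_2}$ of these events occur at the same time. Therefore
\[
\sum_\bb\bP(X_\bb>0)\ge\Gamma^{J_0}Q^{-C_2-C_3-d-6}=\Gamma^{J_0}Q^{1-J_0}\ge Q^{C_1J_0+1}.
\]

By Lemma \ref{lem:word}(1), $X_\bb$ vanishes unless $F^{(2)}_\bb(B_2)$ meets $S_*$. The pairs $\bb$ with this property form a bipartite graph of degree at most $Q^{C_1J_0}$. To see this, fix one of the two prefixes and apply \eqref{eq:absorb} and Proposition \ref{prop:one} block by block.

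By Lemma \ref{lem:prob}, the probability that no event $\mathcal E_\ba$ occurs is at most $e^{-Q}$. There are at most $2Q^C$ choices of $(S_*,\vartheta)$. So we can fix the vectors in such a way that some $\mathcal E_\ba$ occurs for each choice.

Now let $S$ be any rich leaf, with representative $S_*$. Take $\vartheta=-\beta/3$ if $\iota_S\ge0$ somewhere, and $\vartheta=\beta/3$ otherwise. Take $\ba$ such that $F^*S_*$ is heavy, and let $z\in F^*S_*\cap B_1$. By Lemma \ref{lem:net}, $\hat F(z)$ is within $2\delta$ of $S$. By Lemma \ref{lem:word}(1), there is a point $\hat z$ with $\hat F(\hat z)\in S$ and
\[
|\hat z-z|\le2\delta Q^{C_0(NJ+1)}\le\eta/2 .
\]
So $\hat F^*S$ is defined, and $\fm(\hat F^*S,\eta)\ge\fm(F^*S_*,\eta/2)\ge Q^{-3}\eta^d$. This leaf is mature. It is centered by Lemma \ref{lem:word}(2) and the choice of $\vartheta$.
\end{proof}

\section{Stable intersections}\label{sec:proofs}

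\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $z_0\in K\cap K'$ and a small $\delta_0$, and carry out the preceding constructions with $Q$ large.

\emph{The rigid motion.} Let $\Psi$ be the map of Proposition \ref{prop:charts}(3) for the pair $(g,g')$. Its leaves have tilt $O(1/\log Q)$, so $\Psi$ is a pencil for $R_0^L$. The pulled-back leaves $S_t$ are mature and centered. By Lemma \ref{lem:heavy}, one of them is heavy; fix its parameter $t$. Put $\mathsf T(z)=Tz+M^{-1}t$. By Proposition \ref{prop:charts}(1), $|M^{-1}t|\le(2+|z_0|)\delta_0$. So $\mathsf T$ is close to the identity.

\emph{The generators.} Define $\omega^1,\omega^2,\omega^3$ on $\Sigma$ as follows. If $\theta$ begins with a letter, let $\omega^1(\theta)$ be the image under $D\Theta$ of the vector of that letter. Otherwise let $\omega^1(\theta)=0$. Define $\omega^2$ and $\omega^3$ in the same way from blocks and prefixes.

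These functions depend on $\ell$, $N\ell$ and $NJ_0\ell$ symbols. By \eqref{eq:C0} they satisfy the size condition of Lemma \ref{lem:real}. That lemma gives $\Omega$, and likewise $\Omega'$, with $\cC^r$ norms tending to $0$ as $Q\to\infty$. Since $r$ was arbitrary, $\Omega$ and $\Omega'$ can be made as small as we wish in $\cC^\infty$. Fix $Q$.

\emph{Stability.} Let $\hat g,\hat g'$ be $\cC^1$ close to $g-\Omega$ and $g'-\Omega'$, with $|D\hat g|_\alpha,|D\hat g'|_\alpha\le H-1$. We show that $K(\hat g)$ meets $\mathsf T(K(\hat g'))$. This suffices, since $\cC^{1+\alpha}$ small perturbations and small translations give generators of this kind.

The pair $g^\sharp=\hat g+\Omega$, $g'^\sharp=\hat g'+\Omega'$ is admissible. A superscript $\sharp$ will indicate maps built from its branches, with the same vectors as before. If the perturbation is small enough, the maps $F^{(3)\sharp}_\ba\circ R^\sharp_\vartheta$ are word maps that are $\delta$-close to the unperturbed ones.

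Let $S^0$ be the leaf $\{\Psi^\sharp=t\}$ and put $S^1=((R^\sharp_0)^L)^*S^0$. The leaf $S^1$ is mature and centered. For a small enough perturbation, every point of $S_t\cap B_1$ is within $\eta/2$ of $S^1$. Hence $S^1$ is rich. Applying Proposition \ref{prop:three} repeatedly, we obtain rich leaves
\[
S^{i+1}=(\hat F_i)^*S^i,\qquad\hat F_i=F^{(3)\sharp}_{\ba_i}\circ R^\sharp_{\vartheta_i}\qquad(i\ge1).
\]
The nested compact sets $(R_0^\sharp)^L\circ\hat F_1\circ\dots\circ\hat F_i(\overline{B_3})$ all meet $S^0$. They shrink to a point $(x,y)$ with $\Psi^\sharp(x,y)=t$, that is,
\begin{equation}\label{eq:meet}
f^\sharp_\uu(\Theta x)=\mathsf T\big(f'^\sharp_{\uu'}(\Theta'y)\big).
\end{equation}

Let $\theta\in\Sigma$ consist of $\uu$ followed by the paddings and full words of $K$ used above, in order. We use Lemma \ref{lem:marker} and the disjointness of the sets $\cA^i$. They show that $\omega^1$, $\omega^2$ and $\omega^3$ vanish along the orbit of $\theta$, except at the beginnings of the displayed letters, blocks and prefixes, respectively. There they are exactly the translations built into the maps $\hat F_i$.

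Thus $f^\sharp_\uu(\Theta x)$ is the initial point of a solution of \eqref{eq:rec} for $g^\sharp$, with $\omega_i=\omega(\sigma^i\theta)$. By uniqueness and \eqref{eq:model}, it equals $\hat\pi(\theta)+\omega(\theta)=\hat\pi(\theta)\in K(\hat g)$. In the same way $f'^\sharp_{\uu'}(\Theta'y)\in K(\hat g')$. By \eqref{eq:meet}, the two Cantor sets intersect.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
Let $K_s$ be the $d$-fold product of the central Cantor set in $[0,1]$ with ratio $2^{-d/s}$. It is affine and homothetical, it contains $0$, and $\dimL(K_s)=s$. Apply Theorem \ref{thm:main} to $K_s$ and $K_{s'}$.

Near the perturbed sets the generators are still locally affine, with derivatives $2^{d/s}\id$ and $2^{d/s'}\id$. Conjugation by $\mathsf T$ preserves this. The entropy is still $d\log2$. By Bowen's formula, the Hausdorff and box dimensions are still $s$ and $s'$. Taking long cylinders as pieces makes the generators affine on each piece.
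\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Only the choice of $T$ in Proposition \ref{prop:charts} changes. The images under $A_0$ of the weak subspace of $X$, and of the sum of its weak and neutral subspaces, belong to the Oseledets filtration of a complex linear cocycle. So they are complex subspaces. The same holds for $A_0'$.

Let $i\in\{k,k+1\}$. Choose a real subspace $V$ of dimension $i$ between the two subspaces for $K$, and a real subspace $V'$ of dimension $d-i$ between those for $K'$. The top part of $\xi^T_i$ is nonzero whenever $V\oplus TV'=\R^d$.

Since $d$ is even, we can take $V$ and $V'$ both complex, or both equal to the orthogonal sum of a complex subspace and a real line. In either case some unitary $T$ maps $V'$ onto $V^\perp$. The unitary group is connected, so analyticity again gives a suitable $T$ near the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
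Fix $\alpha\in(0,1)$ with $1+\alpha\le r$. Let $g\in\cG^r$, $s=\dimL(K(g))$ and $0<\epsilon<s$. Apply Theorem \ref{thm:main} to $K(g)$ and a translate of $K_{d-s+\epsilon}$ that meets it. We obtain a set $K'$ of box dimension $d-s+\epsilon$, and open subsets of $\cG^r$ arbitrarily near $g$ on which $K(\hat g)-K'$ contains a ball. There
\[
d\le\dimHD(K(\hat g)\times K')\le\dimHD(K(\hat g))+d-s+\epsilon .
\]
By upper semicontinuity, $\dimL(K(\hat g))<s+\epsilon$ for $\hat g$ near $g$. Hence, for every $\epsilon>0$, the inequality $\dimHD>\dimL-2\epsilon$ holds on an open and dense subset of $\cG^r$. Let $\epsilon\to0$ along a sequence and use \eqref{eq:FS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:palis}]
For an open set $V\subset\R^d$, let $\cO_V$ be the open set of pairs with $I_s(K,K')\cap V\ne\emptyset$. Suppose that $\dimHD(K)+\dimHD(K')>d$ and $t\in(K-K')\cap V$. Theorem \ref{thm:main}, applied to $K$ and $K'+t$, shows that the pair lies in $\overline{\cO_V}$. So it lies in $\cO_V$ unless it belongs to the nowhere dense closed set $\partial\cO_V$. Taking $V=\R^d$ proves (1).

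For (2), remove the sets $\partial\cO_V$ for $V$ in a countable basis of $\R^d$, and keep only the pairs for which both sets satisfy Theorem \ref{thm:dim}. What remains is residual. If the sum of the dimensions exceeds $d$, then $I_s$ meets every basic open set that meets $K-K'$. If the sum is less than $d$, then $\dimB(K-K')\le\dimB(K)+\dimB(K')<d$.
\end{proof}

\appendix

\section{The graph transform}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:graph}]
Write $F=(F_W,F_U)=D+R$, where $R=O_n(\zeta)$ in $\cC^{1+\alpha}$. By \eqref{eq:rates}, $\|DF_U\|\le2\lambda^{1-\kappa}$. Recall that $\kappa\le\alpha/10$.

\emph{The weak equations.} The equation $F_W=\varphi\circ F_U$ reads $w=\Upsilon(w,u)$, where
\[
\Upsilon=(D|_W)^{-1}(\varphi\circ F_U-R_W).
\]
On $B_5^W\times B_4^U$, both $\|D\Upsilon\|$ and $|D\Upsilon|_\alpha$ are at most $C\tau\lambda^{-1+4\kappa}\lambda^{1-\kappa}=C\tau\lambda^{3\kappa}$. By hypothesis the equation has a solution in $B_3$. By the contraction principle it has a unique solution $w=\tilde\varphi(u)\in B_5^W$ for each $u\in B_4^U$. The formula $D\tilde\varphi=(\id-\partial_w\Upsilon)^{-1}\partial_u\Upsilon$ shows that $\|D\tilde\varphi\|\le\tau$ and $|D\tilde\varphi|_\alpha\le\tau$.

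\emph{The neutral equations.} Put $G(u)=F_U(\tilde\varphi(u),u)$. Then $G=D|_U+O_n(\zeta)$ in $\cC^{1+\alpha}$. Let $A^0$ agree with $D\psi(G(0))$ on $E^{\rm n}$ and vanish on $E^{\rm s}$. It is $\tau$-close to a co-isometry. By \eqref{eq:rates}, there is $M_0\in\GL(q,\R)$ with $\|M_0\|\le2\lambda^{-1-\kappa}$ such that $\tilde A=M_0A^0D|_U$ is a co-isometry. It vanishes on $E^{\rm s}$.

Put $\tilde\psi=M_0\,\psi\circ G$. Then
\begin{align*}
\|D\tilde\psi-\tilde A\|&\le C\lambda^{-1-\kappa}\big(\tau\lambda^{(1-\kappa)(1+\alpha)}+\tau\lambda^{1+4\kappa}+O_n(\zeta)\big),\\
|D\tilde\psi|_\alpha&\le C\lambda^{-1-\kappa}\big(\tau\lambda^{(1-\kappa)(1+\alpha)}+O_n(\zeta)\big).
\end{align*}
Both quantities are at most $C\tau\lambda^{3\kappa}\le\tau$. The set $F^*S$ is the zero set of $\tilde\Phi=(w-\tilde\varphi(u),\tilde\psi(u))$, and it meets $B_3$.

\emph{Items (1) and (2).} The map $F$ sends $F^*S$ into the graph of $\varphi$, and $F_U$ is $2\lambda^{1-\kappa}$-Lipschitz. This gives (1). For $z=(w,u)\in B_4$ we have
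\begin{align*}
|w-\tilde\varphi(u)|&\le2|w-\Upsilon(z)|\le2\lambda^{-1+4\kappa}|\Phi(F(z))|,\\
|\tilde\psi(u)|&\le\|M_0\|\big(|\psi(F_U(z))|+O_n(\zeta)|w-\tilde\varphi(u)|\big).
\end{align*}
Together these give (2).

\emph{The cones and item (3).} The conormal form of $F^*S$ is a nonzero multiple of $F^*\xi$. Since $F$ is a product, $F^*$ preserves each bidegree exactly, and there it equals $D^*+O_n(\zeta)$. The map $D^*$ preserves the span of the top pairs and its orthogonal complement.

On the top span, the singular values of $D^*$ are $\lambda^{v+(1+\vartheta)(v'+1)+o(1)}$ for $i=k$ and $\lambda^{v+1+(1+\vartheta)v'+o(1)}$ for $i=k+1$. A pair that is not top omits a weak coordinate or contains a strong one. So the norm of $D^*$ on the complement is smaller by a factor $\lambda^{4\kappa}$. Hence $F^*$ preserves \eqref{eq:cone}, and it multiplies the norms of forms satisfying \eqref{eq:cone} as stated in (3).
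\end{proof}

\end{document}
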